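\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\varOmega}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\newcommand{\II}{\mathbb I}
\newcommand{\TT}{\mathsf T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}
\renewcommand{\d}{\,{\rm d}}
\newcommand{\Step}[1]{\medskip\noindent{\it #1}.}
\allowdisplaybreaks

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Convergence of the immersed boundary method\\[.2em]
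for finitely-strained elastic bodies\\[.2em]
in a Navier-Stokes fluid.}

\bigskip\bigskip

\begin{center}\begin{minipage}{14.5cm}\small
{\bf Abstract.}
Peskin's immersed boundary method is analyzed for an incompressible elastic
body of full dimension which moves and deforms at large strains in a
Navier-Stokes fluid, in two or three dimensions. The scheme is fully discrete
and explicitly coupled. The time step, the marker spacing, and the width of
the discrete delta function may all be proportional to the grid size $h$.
The stress is switched off in elements whose distortion exceeds a fixed
threshold. Velocities and marker positions are proved to converge in the
maximum norm with every order less than one, on any time interval on which a
piecewise regular solution exists. Order one cannot be exceeded. No convexity
or growth condition on the stored energy is needed. Up to a time independent
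of $h$ the threshold is never reached, so that the unmodified method converges
there, too. Materials with internal variables are also covered.
\end{minipage}\end{center}

\section{Introduction}

The {\it interaction of a viscous fluid with a soft solid} at {\it large
strains} couples equations posed naturally in the Eulerian frame with
equations posed naturally in the Lagrangian frame. The {\it immersed boundary}
(IB) {\it method} of C.S.\,Peskin \cite{Pes72,Pes02} keeps both frames. The
Navier-Stokes equations are solved on a fixed Cartesian grid, the solid is a
cloud of markers, and a discrete delta function transfers forces and
velocities between them. The version for hyperelastic bodies of full dimension
\cite{BGHP08,DevPes12,WVLG23} is a standard tool in biomechanics, cf.\ the
survey \cite{GriPat20}.

Whether the method converges for the coupled nonlinear evolution is a
long-standing question. After the one-dimensional study \cite{BeyLeV92},
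Y.\,Mori \cite{Mor08} proved convergence for a stationary Stokes flow driven
by a prescribed force on a fixed curve, see also \cite{LiuMor14}. J.\,Tong
\cite{Ton21} estimated the effect of regularizing the delta function for an
elastic string in a planar Stokes flow, with space and time kept continuous.
For finite-element variants, energy stability is known, as well as error
estimates for the linear problem solved in one time step \cite{BCG15,BofGas17}.
A.\,Milewski and C.S.\,Peskin \cite{MilPes25} proved convergence for one
elastically bound particle in a planar Navier-Stokes flow, where the delta
function has a fixed width already in the continuous model. To our knowledge,
no convergence proof covers a deforming solid when the width of the delta
function vanishes together with the grid size.

The goal of this article is to give such a proof for bodies of full dimension.
The obstacle is that the velocity gradient jumps across the surface of the
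body. The discrete deformation gradient then cannot be expected to converge
uniformly, and the usual way of controlling a nonlinear stress by inverse
inequalities is not available. We use instead the idea by which
T.\,Roub\'\i\v cek \cite{Rou25} treated a staggered time discretization of
Eulerian visco-elastodynamics. The elastic stress is {\it truncated} at a fixed
level $\lambda$, so that it vanishes under too large a stretch or compression,
and it is taken explicitly from the previous time level. Being bounded, it can
be handled by the viscosity alone, whatever the shape of the stored energy. The
level $\lambda$ lies beyond the range of the exact solution and is never sent
to infinity.

With this safeguard, we obtain the error $O(h^\theta)$ in the maximum norm for
every $\theta<1$, on any time interval on which a piecewise regular solution
exists. We then show that the safeguard is idle up to a time independent of
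$h$, which gives the same estimate there for the classical method. For later
times, the classical method is covered as long as its mesh distortion stays
bounded. We do not treat thin membranes, walls, or a solid whose density or
viscosity differs from that of the fluid.

In \cite{Rou25}, a bounded stress yields a Lipschitz velocity thanks to a
higher-order viscosity. Here the viscosity is Newtonian, and two other devices
are needed. First, errors are measured in {\it weighted norms with a moving
singularity}, which are strong enough to control gradients along trajectories
but in which a thin layer is still small. The corresponding Stokes estimate
adapts E.M.\,Stein's argument for power weights \cite{Ste57}. Second, the exact
solution is composed with a map which moves its interface towards the computed
one, as is customary in uniqueness proofs for fluid-solid systems, cf.\
e.g.\ \cite{GlaSue15}. Our map follows the error only above a {\it length scale
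that grows exponentially in time} while remaining $O(h)$. Below this scale, we
rely only on the boundedness of the stress.

The symbol $|\cdot|$ stands for the Euclidean norm, the operator norm of a
matrix, the distance on the torus, or the measure of a set. Further, $B(x,\varrho)$
is a ball, $\|\cdot\|_\infty$ is the supremum norm in space, $q'=q/(q{-}1)$, and
$\M f$ is the Hardy-Littlewood maximal function of $|f|$. The main symbols are
listed in Table~1.

\begin{center}\small
\fbox{\begin{tabular}{ll}
$v$, $p$ velocity and pressure, & $h$ grid size,\\
$y$ deformation, $F=\nabla y$, & $\delta$ size of the Lagrangian mesh,\\
$\B$ the body at time $0$, & $\tau$ time step, $t_k=k\tau$,\\
$\varphi$ stored energy, $S=\varphi_F'$, & $\lambda$ truncation level,\\
$\TT$ elastic Cauchy stress, & $\J$ interpolation from the grid,\\
$\mu$ viscosity, $g$ bulk force, & $Q$ grid cell, $K$ element, $A$ marker,\\
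$I=[0,T]$ time interval, & ${\rm GL}_d^+$ matrices with positive determinant.
\end{tabular}}

\smallskip{\sl Table 1.} The main symbols.
\end{center}

Section~\ref{sec-model} states the continuous problem.
Section~\ref{sec-disc} introduces the scheme and proves the error estimate.
Section~\ref{sec-ext} extends it to inelastic and active materials.

\section{The fluid-solid system and its energetics}\label{sec-model}

\subsection{The kinematics}

The container is the periodic box $\Om=\R^d/\Z^d$ with $d=2$ or $3$. Every map
of $\Om$ into itself below is the identity plus a periodic displacement, so
that gradients and differences of such maps make sense. The body initially
occupies an open set $\B\subset\Om$ with Lipschitz boundary. One velocity
field $v$ moves both the fluid and the solid:
\begin{equation}\label{flow}
\partial_ty(t,X)=v(t,y(t,X)),\qquad y(0,X)=X .
\end{equation}
Thus $F=\nabla y$ satisfies $\partial_tF=\nabla v(t,y)F$, and $\det F=1$ when
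$\dv v=0$.

\subsection{The stresses and the dynamics}

As usual for the IB method \cite{BGHP08}, both media have unit density and the
same viscosity $\mu>0$. The solid carries in addition the Piola stress
$S=\varphi_F'$ of a stored energy $\varphi=\varphi(X,F)$, so it is of
Kelvin-Voigt type. The system consists of \eqref{flow}, of $v(0)=v_0$, and of
\begin{subequations}\label{system}\begin{align}
&\partial_tv=\dv\big(\mu\nabla v-p\II+\TT-v{\otimes}v\big)+g,\qquad\dv v=0,
\label{momentum}\\
&\TT(t,y(t,X))=\begin{cases}\bar S(t,X)F(t,X)^\top&\text{for }X\in\B,\\
0&\text{otherwise},\end{cases}\qquad\bar S(t,X):=S(X,F(t,X)).
\end{align}\end{subequations}
Equation \eqref{momentum} is meant in distributions on the whole $\Om$, so it
contains the balance of tractions on the interface. Testing it by $v$ gives the
{\it energy-dissipation balance}
\[
\frac{\rm d}{{\rm d}t}\bigg(\int_\Om\frac{|v|^2}2\d x+\int_\B\varphi(X,F)\d X\bigg)
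+\mu\int_\Om|\nabla v|^2\d x=\int_\Om g\cdot v\d x .
\]
An explicit coupling does not inherit this balance, and we will not use it.

\section{The staggered immersed boundary discretization}\label{sec-disc}

We approximate solutions of the following kind. As usual in error analysis,
their existence is a hypothesis.

\begin{definition}[Piecewise regular solutions]\label{def}
A solution $(v,p,y)$ of \eqref{flow}--\eqref{system} is piecewise regular if $v$
is Lipschitz continuous on $I{\times}\Om$ and if $\nabla v$, $\partial_tv$, and $p$
are Lipschitz continuous on each of the two sets
$\{(t,y(t,X));\ t\in I,\ X\in\B\}$ and $\{(t,y(t,X));\ t\in I,\ X\notin\overline\B\}$.
\end{definition}

By \eqref{flow}, also $F$, $\bar S$, and $\TT$ are then Lipschitz continuous on
either side of the interface. All these fields except $v$ may jump across it.

The solid is discretized by a conforming simplicial mesh, whose vertices are
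called {\it markers} and whose union is denoted by $\B_\delta$. The discrete
delta function is built from a function $\chi:\R\to\R$. With an arbitrary fixed
$\kappa\ge1$, we assume:
\begin{subequations}\label{ass}\begin{align}
&S\text{ is locally Lipschitz on }\Om{\times}{\rm GL}_d^+,\qquad
g\text{ is Lipschitz on }I{\times}\Om,\\
&\chi\in C^1_{\rm c}(\R),\qquad\textstyle\sum_{i\in\Z}\chi(s{-}i)=1,\qquad
\sum_{i\in\Z}i\,\chi(s{-}i)=s\quad\text{for all }s\in\R,\label{ass-chi}\\
&\text{each element has diameter at most $\delta$ and contains a ball of radius }
\delta/\kappa,\\
&\text{$\B_\delta$ and $\B$ coincide outside the $\kappa h$-neighbourhood of }\partial\B,
\label{ass-B}\\
&1/h\text{ and }T/\tau\text{ are integers},\qquad\tau\le\kappa h,\qquad\delta\le\kappa h .
\end{align}\end{subequations}
Peskin's four-point function \cite{Pes02} and the centered B-splines of degree at
least two satisfy \eqref{ass-chi}.

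For the fluid we use the marker-and-cell differences \cite{HarWel65}. Grid
functions are indexed by $x\in\Om_h=h\Z^d/\Z^d$, and the $a$-th component of a
vector field is located at $x+\frac h2e_a$. In norms and integrals, the value
with index $x$ is extended constantly to the {\it cell} $x+[0,h)^d$, and
$(\cdot,\cdot)_h$ is the resulting $L^2$-product. With the forward and backward
difference quotients $D_j^\pm$, we put
\begin{align*}
&(\nabla_hp)_a=D_a^+p,\qquad(\nabla_hu)_{aj}=D_j^+u_a,\qquad
\dv_hu=\textstyle\sum_aD_a^-u_a,\qquad(\dv_hG)_a=\sum_jD_j^-G_{aj},\\
&\Delta_h=\dv_h\nabla_h,\qquad
\mathcal C(u)_{aj}(x)=\tfrac14\big(u_a(x){+}u_a(x{+}he_j)\big)\big(u_j(x){+}u_j(x{+}he_a)\big).
\end{align*}
The inverse $\Delta_h^{-1}$ is set to zero on constants, and
$\PP=\II-\nabla_h\Delta_h^{-1}\dv_h$ is the orthogonal projection onto the kernel
of $\dv_h$. The IB interpolation is
\[
(\J u)_a(x)=\sum_{x'\in h\Z^d}u_a(x')\,\chi_d\Big(\frac{x-x'}h-\frac{e_a}2\Big)
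\qquad\text{with }\ \chi_d(x)=\prod_{j=1}^d\chi(x_j),
\]
and $\J^*$ is its adjoint, i.e.\ $(\J^*f,u)_h=\int_\Om f\cdot\J u\d x$.

The discrete deformation $y_h^k$ is continuous and piecewise affine on
$\B_\delta$, with gradient $F_K^k$ on the element $K$. Fix one vertex $X_K$ of
each $K$, and say that $K$ {\it sits} in the cell containing $y_h^k(X_K)$. We call
$K$ {\it active} at step $k$ if
\begin{equation}\label{active}
|F_K^k|\le\lambda,\qquad\det F_K^k\ge\frac1\lambda,\qquad
\sum_{K'\text{ sits in the same cell as }K}|K'|\le\lambda h^d .
\end{equation}
The {\it truncated stress} is $S_K^k=S(X_K,F_K^k)$ if $K$ is active and $S_K^k=0$
otherwise. The first two conditions are a sharp version of the cut-off in
\cite{Rou25}. The third one limits the compression as seen by the grid. Inactive
elements keep moving, and may become active again.

Let $\pi_A$ be the piecewise affine hat function of the marker $A$. Starting from
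$y_h^0=\,$identity and $v_h^0=\PP\J^*v_0$, the scheme for $k=1,...,T/\tau$ is
\begin{subequations}\label{scheme}\begin{align}
&\frac{v_h^k-v_h^{k-1}}\tau+\dv_h\mathcal C(v_h^{k-1})-\mu\Delta_hv_h^k+\nabla_hp_h^k
=f^{k-1}+\J^*g(t_{k-1}),\qquad\dv_hv_h^k=0,\label{scheme-v}\\
&y_h^k(A)=y_h^{k-1}(A)+\tau\,(\J v_h^k)\big(y_h^{k-1}(A)\big)\qquad\text{for all markers }A,
\label{scheme-y}
\intertext{where the nodal forces are spread to the grid by requiring, for all grid
fields $\phi$,}
&(f^k,\phi)_h=\sum_A\mathsf f_A^k\cdot(\J\phi)\big(y_h^k(A)\big)\qquad\text{with }\
\mathsf f_A^k=-\sum_K|K|\,S_K^k\,\nabla\pi_A|_K .\label{scheme-f}
\end{align}\end{subequations}
Each step is one linear Stokes problem with constant coefficients, so the iterates
always exist. By the {\it classical scheme} we mean \eqref{scheme} with
$S_K^k=S(X_K,F_K^k)$ for all $K$. Then $\mathsf f_A^k$ is minus the derivative of
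$\sum_K|K|\varphi(X_K,F_K^k)$ with respect to $y_h^k(A)$, as in \cite{DevPes12}.

\begin{proposition}[Convergence of the immersed boundary method]\label{main}
Let \eqref{ass} hold and let $(v,p,y)$ be a piecewise regular solution on $I$. There
is $\lambda_0$ such that, for every $\lambda\ge\lambda_0$ and $0<\theta<1$, there are
$C$ and $h_0>0$, independent of $\tau$, $\delta$, and the mesh, with the following
properties for $h\le h_0$ and $0\le k\le T/\tau$:
\begin{itemize}
\item[\rm(i)] $\displaystyle\|\J v_h^k-v(t_k)\|_\infty+\max_A|y_h^k(A)-y(t_k,A)|\le Ch^\theta$.
\item[\rm(ii)] $y_h^k$ is the nodal interpolant of a diffeomorphism of $\Om$ with
bi-Lipschitz constant at most $C$. Moreover,
$\|\nabla y_h^k-F(t_k)\|_{L^1(\B_\delta)}\le Ch^\theta$, and the inactive elements have
total volume at most $Ch^\theta$.
\item[\rm(iii)] All elements are active for $t_k\le T_0$, where $T_0>0$ is independent
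of $\theta$ and of the discretization. In particular, the classical scheme satisfies
{\rm(i)} and {\rm(ii)} for $t_k\le T_0$.
\end{itemize}
\end{proposition}

\begin{proof}
There are eight steps. The first two provide linear tools, Steps 3--7 form an
induction over the time levels, and Step 8 draws the conclusions.

\Step{Step 1: The choice of $\lambda$ and of the norms}
Let $L\ge1$ bound the bi-Lipschitz constants of $y(t)$, and the suprema and the
(piecewise) Lipschitz constants of $v$, $\nabla v$, $\partial_tv$, $p$, $g$, $F$,
$\bar S$, and $\TT$. Put
\[
L_1={\rm e}^{2(LT+1)},\qquad R=L_1(2L_1{+}3\kappa),\qquad\lambda_0=2L+(2R)^d .
\]
Fix $\lambda\ge\lambda_0$, $\theta\in(0,1)$, and $q\in(1,2)$ with $\theta q<1$, and let
$r=4/(1{-}\theta)$. Generic constants $C$ and $c>0$ may depend on these numbers and on
the data. Until Step 8, they do {\it not} depend on the parameters $\epsilon$ and
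$\varLambda$ of Step 3. How small $h$ must be may depend on $\epsilon$ and $\varLambda$.

For $z\in\Om$ we define
\[
\|f\|_z=\bigg(\int_\Om|f(x)|^q\,|x-z|^{\theta q-d}\d x\bigg)^{1/q},\qquad
\|f\|_*=\sup_{z\in\Om}\|f\|_z\le C\|f\|_\infty .
\]
If $Z$ is a $2L$-bi-Lipschitz homeomorphism of $\Om$, $w$ is Lipschitz, and
$\varrho,\eta>0$, then
\begin{subequations}\begin{align}
&\int_{B(z,\varrho)}|f|\d x\le C\varrho^{d-\theta}\|f\|_z,\label{ball}\\
&\|\M f\|_z\le C\|f\|_z,\qquad\|f\circ Z\|_z\le C\|f\|_{Z(z)},\label{max}\\
&\Big\|\frac{w-w(z)}{|\cdot-z|}\Big\|_z\le C\|\nabla w\|_z,\label{hardy}\\
&\Big\|\min\Big(1,\frac\eta{\dist(\cdot,Z(\partial\B))}\Big)\Big\|_*\le C\eta^\theta .
\label{layer}
\end{align}\end{subequations}
Indeed, \eqref{ball} is H\"older's inequality. The weight belongs to the class
$A_1\subset A_q$, so \eqref{max} follows from Muckenhoupt's theorem \cite{Muc72} and from
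a change of variables. For \eqref{hardy}, bound the quotient by
$\int_0^1|\nabla w(z+s(x{-}z))|\d s$ on the unit cube centered at $z$. The integrand has
norm at most $s^{-\theta}\|\nabla w\|_z$. For \eqref{layer}, the $\eta$-neighbourhood of
$Z(\partial\B)$ meets $B(z,\varrho)$ in measure at most $C\varrho^{d-1}\min(\varrho,\eta)$.
Summing over dyadic $\varrho$ and using $0<\theta q<1$, we bound the norm of its
indicator function by $C\eta^\theta$. Hence the left-hand side of \eqref{layer} is at most
$C\sum_{j\ge0}2^{-j}(2^j\eta)^\theta$.

A {\it path} is a sequence $(z_k)$ in $\Om$ with $|z_k-z_{k-1}|\le(L{+}1)\tau$. For a
sequence of functions $f=(f^k)$ we set
\[
[f]_n=\sup_{\text{paths}}\Big(\sum_{k=1}^n\tau\|f^k\|_{z_k}^q\Big)^{1/q}.
\]

We also record a property of $\J$. By \eqref{ass-chi}, the function
$\hat\chi(s)=-\sum_{i\ge0}\chi'(s{+}i)$ has compact support, and
$\sum_iu_i\chi'(s{-}i)=\sum_i(u_{i+1}{-}u_i)\hat\chi(s{-}i)$. The choice $u_i=i$ gives
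$\sum_i\hat\chi(s{-}i)=1$. Therefore
\begin{equation}\label{gradJ}
\partial_j(\J u)_a(x)=\sum_{x'\in h\Z^d}D_j^+u_a(x')\,\psi_{aj}\Big(\frac{x-x'}h\Big),
\qquad\sum_{i\in\Z^d}\psi_{aj}(\cdot-i)=1=\int_{\R^d}\psi_{aj}\d x,
\end{equation}
with fixed $\psi_{aj}\in C_{\rm c}(\R^d)$. Call $\int f\psi\d x$ a {\it local mean} of $f$
near $x$ if $\int\psi\d x=1$, $|\psi|\le Ch^{-d}$, and $\psi=0$ outside $B(x,Ch)$. Entry
by entry, $\J^*f$ and $\J\J^*f$ are local means of $f$, and $\nabla_h\J^*f$ and
$\nabla\J\J^*f$ are local means of $\nabla f$.

\Step{Step 2: A weighted estimate for the discrete Stokes problem}
Let $n\tau\le T$. Suppose that grid fields $u^k$ satisfy $\PP u^0=0$ and, for $1\le k\le n$,
\begin{equation}\label{stokes}
\Big(\frac{u^k-u^{k-1}}\tau,\phi\Big)_h+\mu(\nabla_hu^k,\nabla_h\phi)_h
=(G^k,\nabla_h\phi)_h+(b^k,\phi)_h\qquad\text{whenever }\dv_h\phi=0 .
\end{equation}
With $\beta_k=\|G^k\|_*+\|b^k\|_*$, we claim that
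\begin{subequations}\label{stokes-est}\begin{align}
[\nabla_hu]_n^q&\le C\sum_{k=1}^n\tau\big(\beta_k+\|\dv_hu^k\|_*\big)^q,\label{stokes-grad}\\
\|u^n\|_\infty&\le C\|\dv_hu^n\|_*+C\Big(\sum_{k=1}^n\tau\beta_k^r\Big)^{1/r}.\label{stokes-sup}
\end{align}\end{subequations}

We begin with kernel bounds, convolutions being normalized as $h^d\sum_{x'}$. Let $D^\nu$
be a product of $\nu\in\{1,...,4\}$ difference quotients and let $\varrho=h+\sqrt s$. The
symbol of $D^\nu{\rm e}^{s\Delta_h}$ is periodic, and its derivatives of order $m$ are
bounded on $[-\frac\pi h,\frac\pi h]^d$ by $C_m\varrho^{m-\nu}{\rm e}^{-c\varrho^2|\xi|^2}$.
Integration by parts bounds the kernel on $h\Z^d$ by
$C_m\varrho^{-d-\nu}(1{+}|x|/\varrho)^{-m}$. We sum over the periods if $s\le1$. If $s\ge1$,
the Fourier series gives the bound $C{\rm e}^{-cs}$. Thus the kernel on $\Om_h$ is at most
$C(h{+}\sqrt s{+}|x|)^{-d-\nu}$. Since
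$D^\nu\Delta_h^{-1}=-\int_0^\infty D^\nu{\rm e}^{s\Delta_h}\d s$, we obtain for $\nu=1,2$:
\begin{subequations}\begin{align}
&\text{the kernel of $D^\nu\Delta_h^{-1}$ is bounded by }\ C(h+|x|)^{2-d-\nu},\label{ker1}\\
&\text{the kernel of $D^\nu{\rm e}^{s\Delta_h}\PP$ is bounded by }\
C(h+\sqrt s+|x|)^{-d-\nu}.\label{ker2}
\end{align}\end{subequations}
Applying \eqref{ball} on dyadic balls, we deduce
\begin{equation}\label{smoothing}
\|D^1\Delta_h^{-1}f\|_\infty\le C\|f\|_*,\qquad
\|D^1{\rm e}^{s\Delta_h}\PP f\|_\infty\le Cs^{-(1+\theta)/2}\|f\|_* .
\end{equation}

The mean values of the $b^k$ add to $u^n$ only a constant of size at most
$C\sum_k\tau\beta_k$. The rest of $b^k$ equals $\dv_h\nabla_h\Delta_h^{-1}b^k$ and can be
included in $G^k$ by \eqref{smoothing}. So let $b^k=0$. Then
\begin{equation}\label{duhamel}
u^n=\nabla_h\Delta_h^{-1}\dv_hu^n-\sum_{m=1}^n\tau\int_0^\infty\!\gamma_m(s)\,
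{\rm e}^{\mu s\Delta_h}\PP\dv_hG^{n+1-m}\d s,\qquad
\gamma_m(s)=\frac{s^{m-1}{\rm e}^{-s/\tau}}{\tau^m(m{-}1)!},
\end{equation}
because $(\II-\tau\mu\Delta_h)^{-m}=\int_0^\infty\gamma_m(s){\rm e}^{\mu s\Delta_h}\d s$. Note that
\begin{equation}\label{gamma}
\sum_{m\ge1}\tau\gamma_m=1,\qquad
\int_0^\infty\gamma_m(s)s^{-a}\d s=\frac{\Gamma(m{-}a)}{\tau^a\,\Gamma(m)}\le C_a(m\tau)^{-a}
\quad\text{for }m>a>0 .
\end{equation}
Now \eqref{stokes-sup} follows from \eqref{smoothing}--\eqref{gamma} and H\"older's
inequality, as $r'(1{+}\theta)/2<1$.

For \eqref{stokes-grad}, we first need an unweighted bound. The Marcinkiewicz multiplier
theorem \cite{Gra14}, transferred to $\Z^N$ \cite{deL65,Jod70}, says the following. If a
smooth $2\pi$-periodic symbol $\sigma$ satisfies $|\xi^\iota\partial^\iota\sigma(\xi)|\le1$ on
$[-\pi,\pi]^N$ for all $\iota\in\{0,1\}^N$, then its convolution operator has norm at most
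$C(q,N)$ on $\ell^q(\Z^N)$. By cutting off after many periods, the same holds for sequences
periodic in some of the variables. With $\sigma_j={\rm e}^{{\rm i}\xi_j}-1$ and
$\varSigma=\sum_{j=1}^d|\sigma_j|^2$, the symbols
\[
\frac{\sigma_j\overline{\sigma_l}}{\varSigma+a}\qquad\text{and}\qquad
\frac{\mu\tau h^{-2}\varSigma}{1-{\rm e}^{-{\rm i}\xi_0}+\mu\tau h^{-2}\varSigma+a}
\]
satisfy this condition up to a constant independent of $a>0$, $\tau$, and $h$. Here we use
that the modulus of the last denominator dominates both $|1-{\rm e}^{-{\rm i}\xi_0}|$ and
$\mu\tau h^{-2}\varSigma$. Let $a\to0$. Up to shifts and constant factors, the entries of
$D^2\Delta_h^{-1}$ and of the operator $\mathcal T:(G^k)\mapsto(\nabla_h\PP u^k)$ are sums of
products of the resulting operators. So both are uniformly bounded in the unweighted
$\ell^q$-norm over space and time.

Fix a path and put $r_i=2^i\cdot24(L{+}1)\kappa h$. Let $\mathcal A_i$ be the set of pairs
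$(k,x)$, $x\in\Om_h$, with $r_{i-1}<|x-z_k|\le r_i$, the lower bound being omitted for $i=0$.
For grid functions, replacing the weight by $r_i^{\theta q-d}$ on $\mathcal A_i$ gives an
equivalent norm. Let $|i-j|\ge2$, $\varrho=\max(r_i,r_j)$, $(k,x)\in\mathcal A_i$, and
$(k{+}1{-}m,x')\in\mathcal A_j$. If $8(L{+}1)m\tau\le\varrho$, then $|x-x'|\ge\varrho/8$.
Otherwise $m>3$. By \eqref{ker2} and \eqref{gamma}, the kernel of $\mathcal T$ between these
two points is at most
\[
\mathcal K_m=C\int_0^\infty\gamma_m(s)(\sqrt s+\varrho)^{-d-2}\d s\qquad\text{or}\qquad
\mathcal K_m=C(m\tau)^{-(d+2)/2},
\]
respectively. Hence $\sum_m\tau\mathcal K_m\le C(\varrho^{-d}+\varrho^{-d/2})\le C\varrho^{-d}$,
because $\varrho\le C$ if both sets are nonempty. By Young's inequality in time and H\"older's
inequality in space, the block $1_{\mathcal A_i}\mathcal T1_{\mathcal A_j}$ has unweighted norm
at most $C\varrho^{-d}r_i^{d/q}r_j^{d/q'}$. The weight contributes the factor
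$(r_i/r_j)^{\theta-d/q}$. So the weighted norm of this block is at most
\[
C\,2^{-\theta(j-i)}\quad\text{if }i\le j,\qquad\qquad C\,2^{-(d-\theta)(i-j)}\quad\text{if }i\ge j .
\]
For $|i-j|\le1$, the same holds by the unweighted bound. These numbers are summable in $i-j$,
so $\mathcal T$ is bounded in the weighted norm. The same argument without the time variable
applies to $D^2\Delta_h^{-1}$, by \eqref{ker1}. This proves \eqref{stokes-grad}.

\Step{Step 3: The shifted solution and the induction hypothesis}
Let $V^k=\J v_h^k$, and extend the marker motion to all of $\Om$ by
\[
Y^0=\text{identity},\qquad Y^k=Y^{k-1}+\tau V^k\circ Y^{k-1}.
\]
By \eqref{scheme-y}, $y_h^k=\varPi Y^k$, where $\varPi$ is the nodal interpolation. With
parameters $0<\epsilon\le1$ and $\varLambda\ge L\kappa$, to be fixed in Step 7, we introduce
two lengths
\[
\eta_k=\varLambda h\,{\rm e}^{\varLambda t_k}\qquad\text{and}\qquad\ell_k=\eta_k/\epsilon .
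\]
We take $h$ so small that $\ell_k\le1/10$ and $\varLambda\tau\le1$. Starting from
$\zeta^{-1}=\zeta^0=0$, we define recursively
\begin{subequations}\label{shift}\begin{align}
&Z^k=y(t_k)+\zeta^{k-1},\qquad\varPsi^k=y(t_k)\circ(Z^k)^{-1},\qquad H^k=\nabla\varPsi^k-\II,\\
&\wt v^k=v(t_k)\circ\varPsi^k,\qquad w^k=V^k-\wt v^k,\qquad u^k=v_h^k-\J^*\wt v^k,\\
&\zeta^k=\zeta^{k-1}+\tau\,\overline w^k\circ Z^k\qquad(k\ge1),\label{zeta}
\end{align}\end{subequations}
where $\overline w^k(x)$ is the average of $w^k$ over $B(x,\ell_k)$. For any other Eulerian
field $f$ we likewise write $\wt f^{\,k}=f(t_k)\circ\varPsi^k$. We will prove by induction that
\begin{equation}\label{hyp}
\|\nabla\zeta^k\|_\infty\le\frac1{2L},\qquad\|u^k\|_\infty\le h^{\theta/2},\qquad
\|Y^k-y(t_k)-\zeta^k\|_\infty\le\eta_k .
\end{equation}

Fix $0\le n\le T/\tau$ and assume \eqref{hyp} for $k<n$. Then $Z^k$ is a $2L$-bi-Lipschitz
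homeomorphism for $k\le n$. So \eqref{shift} makes sense for $k\le n$, and the $\wt v^k$ are
uniformly Lipschitz. Hence $\|w^k\|_\infty\le C(\|u^k\|_\infty+h)$ and
$\|\nabla V^k\|_\infty\le C(1+\|u^k\|_\infty/h)$. For small $h$, it follows that
\begin{equation}\label{small}
\|w^k\|_\infty\le1\qquad\text{and}\qquad\tau\|\nabla V^k\|_\infty\le\tfrac12\qquad\text{for }k<n .
\end{equation}
Thus $Y^k$ is a $C^1$-diffeomorphism for $k<n$. For every $X$, the sequences
$(Y^{k-1}(X))_{1\le k\le n}$ and $(Z^k(X))_{1\le k\le n}$ are paths. Moreover,
\begin{equation}\label{close}
|Y^{k-1}-Z^{k-1}|\le2\eta_{k-1},\qquad|Y^{k-1}-Z^k|\le2\eta_k,\qquad
|\varPsi^k-\varPsi^{k-1}|\le C\tau\qquad\text{for }1\le k\le n .
\end{equation}

The interface enters through the function
\[
\omega^k=\min\big(1,\eta_k/\dist(\cdot,Z^k(\partial\B))\big),\qquad\text{for which}\quad
\omega^k\ge\eta_k\ge h\quad\text{and}\quad\|\omega^k\|_*\le C\eta_k^\theta
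\]
by \eqref{layer}. For $f\in\{v,\nabla v,\partial_tv,p,\TT\}$ and every $C_1$, there is $C$ such that
\begin{equation}\label{osc}
|f(t,x')-\wt f^{\,k}(x)|\le C\omega^k(x)\qquad\text{whenever }\
|t-t_k|+|x'-\varPsi^k(x)|\le C_1\eta_k .
\end{equation}
Indeed, if $(t,x')$ and $(t_k,\varPsi^k(x))$ lie on the same side of the interface, this is the
Lipschitz continuity. If not, then $\dist(x,Z^k(\partial\B))\le C\eta_k$, so that
$\omega^k(x)\ge c$. Since $\nabla\wt v^k=\wt{\nabla v}^k(\II+H^k)$, the description by local
means in Step 1 gives, for $k\le n$ and $|x'-x|\le Rh$,
\begin{equation}\label{grad-cons}
\big|\nabla_h\J^*\wt v^k(x')-\wt{\nabla v}^k(x)\big|
+\big|\nabla\J\J^*\wt v^k(x')-\wt{\nabla v}^k(x)\big|+|\dv_hu^k(x)|
\le C\big(\M H^k+\omega^k\big)(x).
\end{equation}
For the last term on the left, we used $\dv_hv_h^k=0$ and $\dv v=0$.

\Step{Step 4: Errors accumulated along trajectories}
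For $1\le k\le n$ and a.e.\ $x=Y^{k-1}(X)$, put
\[
e^k(x)=|\nabla_hu^k(x)|+|\nabla w^k(x)|
+\sup_{|x'-x|\le Rh}\big|\nabla V^k(x')-\nabla v(t_k,y(t_k,X))\big| .
\]
Since $V^k=\J u^k+\J\J^*\wt v^k$, we see from \eqref{gradJ} and
\eqref{close}--\eqref{grad-cons} that
\begin{equation}\label{e-bound}
e^k\le C\big(\M\nabla_hu^k+\M H^k+\omega^k\big).
\end{equation}
The quantities to be estimated are
\[
N_k=[e]_k\qquad\text{and}\qquad E_k=N_k+\max_{0\le j\le k}\|u^j\|_\infty,\qquad\text{with }\ N_{-1}=N_0=0 .
\]

Differentiating \eqref{zeta}, we get
\begin{equation}\label{grad-zeta}
|\nabla\zeta^k(X)|\le2L\sum_{j=1}^k\tau\,\big|\nabla\overline w^j(Z^j(X))\big| .
\end{equation}
As $|\nabla\overline w^j|\le\M e^j$, \eqref{max} gives
$\|\nabla\zeta^k\|_X\le C\sum_{j\le k}\tau\|e^j\|_{Z^j(X)}\le CN_k$. We also have
$\varPsi^k(x)=x-\zeta^{k-1}((Z^k)^{-1}(x))$. Therefore, for $k\le n$,
\begin{equation}\label{H-bound}
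\|\nabla\zeta^{k-1}\|_*+\|H^k\|_*\le CN_{k-1}.
\end{equation}
Next, let $1\le k\le n$ and $x=Z^k(X')=Z^{k-1}(X)$. Then $|X-X'|\le C\tau$. The pointwise
inequality $|\zeta(X)-\zeta(X')|\le C|X{-}X'|\,(\M\nabla\zeta(X)+\M\nabla\zeta(X'))$, cf.\
\cite{Haj96}, yields
\[
|\varPsi^k(x)-\varPsi^{k-1}(x)|\le\tau\|w^{k-1}\|_\infty
+C\tau\big(\M\nabla\zeta^{k-1}(X)+\M\nabla\zeta^{k-1}(X')\big).
\]
Together with \eqref{max}, \eqref{zeta}, and \eqref{H-bound}, this shows that
\begin{equation}\label{Psi-bound}
\tau^{-1}\|\varPsi^k-\varPsi^{k-1}\|_*+\max_{j<k}\|\zeta^j\|_\infty\le C(h+E_{k-1}).
\end{equation}

The error accumulated by a particle is measured, for $k<n$, by
\[
\alpha^k(Y^k(X))=\min\Big(1,\ \sum_{j=1}^k\tau\,e^j(Y^{j-1}(X))\Big).
\]
We claim that
\begin{equation}\label{alpha-bound}
\|\alpha^k\|_*\le CN_k .
\end{equation}
Fix $X$, and write $z_k=Y^k(X)$ and $z=z_{k-1}$. The substitution $x\mapsto x+\tau V^k(x)$ gives
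\[
\|\alpha^k\|_{z_k}=\big\|\min(1,\alpha^{k-1}{+}\tau e^k)\,\mathfrak m^{1/q}\big\|_z,\qquad
\mathfrak m(x)=\det\big(\II+\tau\nabla V^k(x)\big)
\bigg(\frac{|x+\tau V^k(x)-z_k|}{|x-z|}\bigg)^{\theta q-d}.
\]
By \eqref{small} and the Lipschitz continuity of $\wt v^k=V^k-w^k$,
\[
\mathfrak m^{1/q}\le1+C\tau+C\tau\Big(|\nabla w^k|+\frac{|w^k-w^k(z)|}{|\cdot-z|}\Big).
\]
We bound the minimum by $1$ where it multiplies the last term, and by $\alpha^{k-1}+\tau e^k$
elsewhere. With \eqref{hardy}, this gives
$\|\alpha^k\|_{z_k}\le(1{+}C\tau)\|\alpha^{k-1}\|_{z_{k-1}}+C\tau\|e^k\|_{z_{k-1}}$.
Since $\alpha^0=0$ and $Y^k$ is onto, \eqref{alpha-bound} follows.

\Step{Step 5: The elastic force}
For a grid field $\phi$ let $\varPhi=\J\phi$. On each cell $Q$, let $\phi^\sharp=\phi_Q^\sharp$
be the maximum of $|\phi|+|\nabla_h\phi|$ within distance $Ch$ of $Q$. Here $C$ is so large that
$|\varPhi|+|\nabla\varPhi|\le C\phi_Q^\sharp$ within distance $(R{+}\lambda\kappa)h$ of $Q$.
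We claim that, for $k<n$,
\begin{equation}\label{force}
\bigg|(f^k,\phi)_h+\int_\Om\wt\TT^k{:}\nabla\varPhi\d x\bigg|
\le C\int_\Om\M(\alpha^k+\omega^k)\,\phi^\sharp\d x .
\end{equation}

Let $\alpha_Q\ge\eta_k$ be the average of $\alpha^k+C_0\omega^k$ over $Q$, where
$C_0=2+2L(R{+}\kappa{+}4L)$. Call $Q$ {\it good} if $\alpha_Q<1$ and {\it bad} otherwise. An
element is good or bad according to the cell in which it sits. Call a cell {\it exposed} if it
lies within distance $Rh$ of a bad cell. On every $Q$ we have
$\alpha_Q\le C\M(\alpha^k{+}\omega^k)$, and on exposed cells we have
$1\le C\M(\alpha^k{+}\omega^k)$. So we may neglect any term bounded by
\begin{equation}\label{negligible}
C\sum_Qh^d\alpha_Q\phi_Q^\sharp+C\sum_{Q\text{ exposed}}h^d\phi_Q^\sharp .
\end{equation}

We first describe the flow near a good cell $Q$. Choose $x_Q=Y^k(X_Q)\in Q$ with
$(\alpha^k{+}C_0\omega^k)(x_Q)\le\alpha_Q$, and let $U_Q=B(X_Q,Rh/L_1)$. Since
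$\dist(x_Q,Z^k(\partial\B))>C_0\eta_k$, \eqref{close} gives
$\dist(U_Q,\partial\B)>(\kappa{+}4L)\eta_k$. By \eqref{ass-B}, $U_Q$ is either contained in
$\B\cap\B_\delta$ or disjoint from $\B\cup\B_\delta$.

Let $m_j$ be the supremum of $|\nabla V^j|$ over $B(Y^{j-1}(X_Q),Rh)$. Then $\tau m_j\le\frac12$,
and $\sum_{j\le k}\tau m_j\le LT+1$ because $\alpha^k(x_Q)<1$. By induction on $j\le k$, the map
$Y^j$ sends $U_Q$ into $B(Y^j(X_Q),Rh)$ and changes distances in $U_Q$ by a factor between
$\prod_{i\le j}(1{-}\tau m_i)\ge1/L_1$ and $\prod_{i\le j}(1{+}\tau m_i)\le L_1$. As $Y^k$ is a
homeomorphism of $\Om$, it follows that $(Y^k)^{-1}(Q)\subset B(X_Q,2L_1h)$. Hence every element
meeting $(Y^k)^{-1}(Q)$ lies in $U_Q$, together with its neighbours. In particular,
\begin{equation}\label{volume}
\sum_{K\text{ sits in }Q}|K|\le|U_Q|\le\lambda_0h^d .
\end{equation}
Now compare the two recursions
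\begin{align*}
\nabla Y^j&=\big(\II+\tau\nabla V^j(Y^{j-1})\big)\nabla Y^{j-1},\\
F(t_j,X_Q)&=\big(\II+\tau\nabla v(t_j,y(t_j,X_Q))\big)F(t_{j-1},X_Q)+O(\tau^2).
\end{align*}
By the definition of $e^j$, we obtain $|\nabla Y^j-F(t_j,X_Q)|\le C(\alpha^k(x_Q)+\tau)$ on $U_Q$.
The operator $\varPi$ preserves affine maps and increases Lipschitz constants on an element by a
bounded factor. Thus, for $X\in U_Q$, $K\subset U_Q$, and all $j\le k$,
\begin{equation}\label{F-good}
|\nabla Y^j(X)-F(t_j,X)|+|F_K^j-F(t_j,X)|\le C\alpha_Q .
\end{equation}
Let $K$ sit in $Q$. If $\alpha_Q\le c$ with $c$ small, then $K$ is active by \eqref{volume} and
\eqref{F-good}, and we can use the local Lipschitz continuity of $S$. If $\alpha_Q>c$, we use that
the truncated stress is bounded. In both cases,
\begin{equation}\label{S-good}
|S_K^k-\bar S(t_k,X)|\le C\alpha_Q\qquad\text{for }X\in K .
\end{equation}

We turn to \eqref{force}. With $\psi=\varPhi\circ Y^k$, formula \eqref{scheme-f} reads
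\[
-(f^k,\phi)_h=\sum_K\int_KS_K^k{:}\nabla\varPi\psi\d X .
\]
Consider the bad elements first. Only active ones contribute. If such a $K$ sits in $Q$, then the
images of its vertices are at most $\lambda\delta$ apart, so $|\nabla\varPi\psi|\le C\phi_Q^\sharp$
on $K$. By \eqref{active}, $|S_K^k|\le C$, and these elements have total volume at most
$\lambda h^d$ for each $Q$. Their contribution is therefore bounded by \eqref{negligible}.

Let $\mathcal G\subset\B$ be the union of the good elements, and write $\bar S=\bar S(t_k)$. The good
elements contribute
\begin{equation}\label{three}
\sum_{K\text{ good}}\int_K(S_K^k-\bar S){:}\nabla\varPi\psi\d X
+\int_{\mathcal G}\bar S{:}\nabla(\varPi\psi-\psi)\d X+\int_{\mathcal G}\bar S{:}\nabla\psi\d X .
\end{equation}
On a good $K$ sitting in $Q$, we have $|\nabla\varPi\psi|\le C\phi_Q^\sharp$ and
$|\varPi\psi-\psi|\le C\delta\phi_Q^\sharp$. So the first term in \eqref{three} is negligible by
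\eqref{volume} and \eqref{S-good}.

In the second term, we apply Green's formula on each good element. The volume integrals are at most
$C\delta|K|\phi_Q^\sharp$, which is negligible because $\delta\le C\alpha_Q$. The integrals over a
face shared by two good elements cancel. Any other face of a good $K$ is shared with a bad element
contained in $U_Q$, so that $Q$ is exposed. Such a face contributes at most
$C\delta^d\phi_Q^\sharp\le C|K|\phi_Q^\sharp$. By \eqref{volume}, the second term is negligible, too.

The third term equals $\int_\Om\TT_h{:}\nabla\varPhi\d x$, where
\[
\TT_h\circ Y^k=1_{\mathcal G}\,\bar S\,(\nabla Y^k)^\top/\det\nabla Y^k .
\]
Both $\TT_h$ and $\wt\TT^k$ are bounded, so their difference is negligible on exposed cells. Let
$x=Y^k(X)$ lie in a cell $Q$ which is not exposed. If $U_Q\subset\B\cap\B_\delta$, then $X$ belongs to
an element contained in $U_Q$, and this element is good. Otherwise $X\notin\B$ and
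$X\notin\mathcal G$. In both cases, $|\TT_h(x)-\TT(t_k,y(t_k,X))|\le C\alpha_Q$ by \eqref{F-good} and
$\det F=1$. Finally, $y(t_k,X)=\varPsi^k(Z^k(X))$ lies within $C\eta_k$ of $\varPsi^k(x)$. So
\eqref{osc} gives $|\TT_h(x)-\wt\TT^k(x)|\le C(\alpha_Q+\omega^k(x))$, and \eqref{force} is proved.

\Step{Step 6: The error equation}
Let $1\le k\le n$ and $\dv_h\phi=0$. In this step, tildes without an index refer to the level $k{-}1$.
By Definition~\ref{def}, equation \eqref{momentum} holds weakly in space at every time. We test it at
time $t_{k-1}$ by $\varPhi\circ(\varPsi^{k-1})^{-1}$ and change variables. Since all fields are
bounded, the quantity
\[
R_0=\int_\Om(\wt{\partial_tv}-\wt g)\cdot\varPhi+(\mathsf S+\wt\TT){:}\nabla\varPhi\d x,\qquad
\mathsf S=\mu\wt{\nabla v}-\wt p\,\II-\wt v{\otimes}\wt v,
\]
satisfies $|R_0|\le C\int_\Om|H^{k-1}|\phi^\sharp\d x$. By \eqref{scheme-v}, the left-hand side of
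\eqref{stokes} for $u^k$ from \eqref{shift} equals $R_1+R_2+R_3-R_0$, where
\begin{align*}
R_1&=(f^{k-1},\phi)_h+\int_\Om\wt\TT{:}\nabla\varPhi\d x,\\
R_2&=\int_\Om\Big(\wt{\partial_tv}-\frac{\wt v^k-\wt v^{k-1}}\tau+g(t_{k-1})-\wt g\Big)\cdot\varPhi\d x,\\
R_3&=\int_\Om\mathsf S{:}\nabla\varPhi\d x
-\big(\mu\nabla_h\J^*\wt v^k-\mathsf P-\mathcal C(v_h^{k-1}),\nabla_h\phi\big)_h .
\end{align*}
Here $\mathsf P$ is the diagonal matrix with $\mathsf P_{aa}(x)=\bar p(x{+}he_a)$, where $\bar p$
consists of the cell averages of $\wt p$. It could be inserted because
$(\mathsf P,\nabla_h\phi)_h=(\bar p,\dv_h\phi)_h=0$.

The term $R_1$ is estimated in \eqref{force}. In $R_2$ we add and subtract
$v(t_k)\circ\varPsi^{k-1}/\tau$, and apply \eqref{osc} to $\partial_tv$. The bracket is then bounded by
\[
C\big(\omega^k+\tau^{-1}|\varPsi^k-\varPsi^{k-1}|+\|\zeta^{k-2}\|_\infty\big).
\]
In $R_3$, by \eqref{gradJ}, the integral equals $(\mathsf S_h,\nabla_h\phi)_h$, where $\mathsf S_h$
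consists of local means of $\mathsf S$. Using \eqref{close}--\eqref{grad-cons} and the boundedness of
$v_h^{k-1}=\J^*\wt v^{k-1}+u^{k-1}$, we find
\[
|R_3|\le C\int_\Om\big(\omega^k+\M H^k+\|u^{k-1}\|_\infty\big)\phi^\sharp\d x .
\]
Altogether, by \eqref{max} and \eqref{H-bound}--\eqref{alpha-bound},
\[
|R_1+R_2+R_3-R_0|\le\int_\Om\rho^k\phi^\sharp\d x\qquad\text{with}\qquad
\|\rho^k\|_*\le C(\eta_k^\theta+E_{k-1}),
\]
where $\rho^k$ does not depend on $\phi$. The last integral is at most
$(\bar\rho^k,|\phi|+|\nabla_h\phi|)_h$, where $\bar\rho^k=C\inf_Q\M\rho^k$ on each cell $Q$. By the
Hahn-Banach theorem, \eqref{stokes} holds with some grid functions satisfying
$|G^k|+|b^k|\le C\bar\rho^k$. Using also \eqref{grad-cons}, we have
\[
\beta_k\le C(\eta_k^\theta+E_{k-1})\qquad\text{and}\qquad\|\dv_hu^k\|_*\le C(\eta_k^\theta+N_{k-1}),
\]
the latter including $k=0$. Moreover, $\PP u^0=0$. Hence \eqref{stokes-est}, \eqref{e-bound}, and
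\eqref{H-bound} yield, for $0\le k\le n$,
\begin{align*}
N_k^q&\le C\sum_{j=1}^k\tau(\eta_j^\theta+E_{j-1})^q,\\
\|u^k\|_\infty&\le C(\eta_k^\theta+N_{k-1})+C\Big(\sum_{j=1}^k\tau(\eta_j^\theta+E_{j-1})^r\Big)^{1/r}.
\end{align*}
Since $q\le r$ and $\eta_k$ increases, we get $E_k^r\le C\eta_k^{\theta r}+C\sum_{j<k}\tau E_j^r$. The
discrete Gronwall inequality and then the bound for $N_k$ once more give
\begin{equation}\label{key}
E_k\le C\eta_k^\theta\qquad\text{and}\qquad N_k^q\le C\sum_{j=1}^k\tau\eta_j^{\theta q}
\qquad\text{for }0\le k\le n .
\end{equation}

\Step{Step 7: Closing the induction}
The numbers $\eta_k^{-\theta q}$ decrease. So summation by parts in the second estimate of \eqref{key}
shows that, along every path,
\begin{equation}\label{abel}
\sum_{k=1}^n\tau\big(\eta_k^{-\theta}\|e^k\|_{z_k}\big)^q\le C .
\end{equation}
From \eqref{grad-zeta}, \eqref{ball}, and \eqref{abel}, we obtain
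\begin{equation}\label{final1}
|\nabla\zeta^n(X)|\le C\sum_{k=1}^n\tau\ell_k^{-\theta}\|e^k\|_{Z^k(X)}\le C\epsilon^\theta .
\end{equation}

Next, fix $X$ and let $d_k=Y^k(X)-y(t_k,X)-\zeta^k(X)$ and $z_k=Y^{k-1}(X)$. As
$y(t_k,X)-y(t_{k-1},X)=\tau\wt v^k(Z^k(X))+O(\tau^2)$, we have
\[
d_k-d_{k-1}=\tau\big(\wt v^k(z_k)-\wt v^k(Z^k(X))\big)
+\tau\big(w^k(z_k)-\overline w^k(Z^k(X))\big)+O(\tau^2).
\]
The first bracket is at most $C(|d_{k-1}|+\tau)$. By \eqref{close},
$B(Z^k(X),\ell_k)\subset B(z_k,3\ell_k)$. So \eqref{ball} and \eqref{hardy} bound the second bracket by
$C\ell_k^{1-\theta}\|e^k\|_{z_k}$. Gronwall's and H\"older's inequalities together with \eqref{abel} give
\begin{equation}\label{final2}
|d_n|\le C\tau+C\epsilon^{\theta-1}\Big(\sum_{k=1}^n\tau\eta_k^{q'}\Big)^{1/q'}
\le C\big(\varLambda^{-1}+\epsilon^{\theta-1}\varLambda^{-1/q'}\big)\eta_n .
\end{equation}
The last inequality is where the exponential growth of $\eta_k$ is used.

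The constants in \eqref{key}--\eqref{final2} do not depend on $n$, $\epsilon$, or $\varLambda$. We first
choose $\epsilon$ so that \eqref{final1} is at most $1/(2L)$. We then choose $\varLambda$ so that
\eqref{final2} is at most $\eta_n$. Finally, we take $h_0$ so small that \eqref{key} gives
$\|u^n\|_\infty\le C(\varLambda{\rm e}^{\varLambda T}h)^\theta\le h^{\theta/2}$ for $h\le h_0$. Thus
\eqref{hyp} holds for $k=n$. By induction, \eqref{hyp} and \eqref{key} hold at all time levels, and so do
their consequences from Steps 3--5.

\Step{Step 8: The error estimates and elimination of the truncation}
From now on $C$ may depend on $\epsilon$ and $\varLambda$, so that $\eta_k\le Ch$. By \eqref{key} and
\eqref{zeta}, $\|w^k\|_\infty+\|\zeta^k\|_\infty\le Ch^\theta$. Now (i) follows from
\[
\|V^k-v(t_k)\|_\infty\le\|w^k\|_\infty+L\|\zeta^{k-1}\|_\infty,\qquad
\|Y^k-y(t_k)\|_\infty\le\eta_k+\|\zeta^k\|_\infty .
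\]

By \eqref{gradJ} and \eqref{ball}, $|\nabla V^j(z)|\le C+Ch^{-\theta}\|\nabla_hu^j\|_z$ for all $z$. By
\eqref{key}, $N_k\le Ct_k^{1/q}h^\theta$. Hence, for every $X$,
\begin{equation}\label{lip}
\sum_{j=1}^k\tau\big|\nabla V^j(Y^{j-1}(X))\big|\le Ct_k+Ch^{-\theta}t_k^{1/q'}N_k\le Ct_k .
\end{equation}
With \eqref{small}, this shows that $Y^k$ is uniformly bi-Lipschitz. Consequently $|F_K^k|\le C$ for all
$K$, and the elements sitting in any one cell have total volume at most $Ch^d$. By \eqref{F-good} if $Q$
is good, and trivially if $Q$ is bad, we have $|F_K^k-F(t_k)|\le C\alpha_Q$ on every $K$ sitting in $Q$.
Step 5 also showed that such a $K$ is active if $\alpha_Q\le c$. Since
$\sum_Qh^d\alpha_Q\le C\|\alpha^k+\omega^k\|_*\le Ch^\theta$, claim (ii) follows.

The scheme does not depend on $\theta$. After decreasing $h_0$, we may therefore use \eqref{lip} with the
constant obtained for $\theta=1/2$. It gives $|\nabla Y^k-\II|\le Ct_k$, and so $|F_K^k-\II|\le Ct_k$. For
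$t_k\le T_0$ with $T_0$ small, the first two conditions in \eqref{active} thus hold, and $Y^k$ is
$2$-bi-Lipschitz. The elements sitting in one cell then lie in a ball of radius $(4{+}\kappa)h\le Rh$, so
the third condition holds as well. Up to time $T_0$, the truncated and the classical scheme therefore
produce the same iterates. This proves (iii).
\end{proof}

\begin{remark}[{\sl The classical scheme at later times}]\upshape
The bi-Lipschitz constant in (ii) depends on $\lambda$, so we cannot show that the truncation stays idle on
the whole of $I$. However, \eqref{active} can be monitored during a computation. If the classical iterates
satisfy \eqref{active} up to some time with any one $\lambda$ independent of $h$, they coincide with the
truncated iterates for the level $\max(\lambda,\lambda_0)$. Then (i) and (ii) hold up to that time. Thus
the classical method can fail to converge to a piecewise regular solution only through an unbounded
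distortion of its Lagrangian mesh.
\end{remark}

\begin{remark}[{\sl Order one cannot be exceeded}]\upshape
Take the neo-Hookean stress $S(X,F)=F$ and the slab $\B=\{0<X_d<\frac12\}$. Let
$a(t)=1-{\rm e}^{-t/\mu}$ in $\B$ and $a(t)=t/\mu$ outside, so that $\mu a'+1_\B\,a=1$. Then
\[
y=X+\frac a{2\pi}\sin(2\pi X_d)\,e_1,\qquad v=\frac{a'}{2\pi}\sin(2\pi x_d)\,e_1,\qquad p=1_\B
\]
is a piecewise regular solution for the Lipschitz force $g=(\frac{a''}{2\pi}+2\pi)\sin(2\pi x_d)e_1$. On
$[-1,1]^d$, the functions $x\mapsto h^{-1}v(T,hx)$ converge uniformly to a piecewise linear function with a
kink. The functions $x\mapsto h^{-1}(\J u)(hx)$, with $u$ any grid field, lie in one fixed
finite-dimensional subspace of $C^1([-1,1]^d;\R^d)$. Hence $\|\J v_h^{T/\tau}-v(T)\|_\infty\ge ch$ for small
$h$, and (i) fails for every $\theta>1$. We leave the endpoint $\theta=1$ open.
\end{remark}

\section{Extension towards inelastic and active solids}\label{sec-ext}

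The proof never used that $S$ has a potential. This lets us add internal variables, such as an inelastic
distortion, damage, or the activation of a muscle. Let $\mathsf c:I{\times}\B\to\R^m$ collect them, and
consider
\begin{equation}\label{internal}
\bar S=S(X,F,\mathsf c),\qquad\partial_t\mathsf c=\mathcal D(X,F,\mathsf c),\qquad\mathsf c(0)=\mathsf c_0 .
\end{equation}
An explicit dependence on time is included by making $t$ a component of $\mathsf c$.

Let $\mathcal D_\lambda=\mathcal D$ if $|F|\le\lambda$, $\det F\ge1/\lambda$, and $|\mathsf c|\le\lambda$, and let
$\mathcal D_\lambda=0$ otherwise. We complete \eqref{scheme} by
\begin{equation}\label{internal-disc}
\mathsf c_K^k=\mathsf c_K^{k-1}+\tau\,\mathcal D_\lambda(X_K,F_K^{k-1},\mathsf c_K^{k-1}),\qquad
\mathsf c_K^0=\mathsf c_0(X_K).
\end{equation}
We also add the condition $|\mathsf c_K^k|\le\lambda$ to \eqref{active}, and set
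$S_K^k=S(X_K,F_K^k,\mathsf c_K^k)$ on active elements.

\begin{proposition}[Convergence with internal variables]
Let $S$ and $\mathcal D$ be locally Lipschitz on $\Om{\times}{\rm GL}_d^+{\times}\R^m$, let $\mathsf c_0$ be
Lipschitz on $\Om$, and let the remaining assumptions in \eqref{ass} hold. Let $(v,p,y,\mathsf c)$ be a
piecewise regular solution of \eqref{flow}--\eqref{system} with \eqref{internal}, and let $\mathsf c$ be
bounded. Then all conclusions of Proposition~\ref{main} hold for the scheme \eqref{scheme} with
\eqref{internal-disc}.
\end{proposition}

\begin{proof}
By \eqref{internal}, $\mathsf c$ and hence $\bar S$ are Lipschitz on $I{\times}\B$. Let $L$ also bound
$|\mathsf c|$ and $|\mathsf c_0|$. The truncated stress is still bounded. It remains to check \eqref{S-good}
and the statements on active elements.

Let $K$ sit in a good cell $Q$ at step $k$, let $X\in K$, and put
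$\varepsilon_j=|\mathsf c_K^j-\mathsf c(t_j,X)|$. The function $\mathcal D_\lambda$ is bounded, and it agrees
with $\mathcal D$ near the range of the exact solution. Since \eqref{F-good} holds for all $j\le k$, we get
\[
\varepsilon_j\le(1+C\tau)\varepsilon_{j-1}+C\tau\alpha_Q\quad\text{for }1\le j\le k,\qquad
\varepsilon_0\le C\delta .
\]
Thus $\varepsilon_k\le C\alpha_Q$. So $K$ is active if $\alpha_Q$ is small, and \eqref{S-good} follows as
before. For (iii), it suffices to add that $|\mathsf c_K^k|\le L+Ct_k\le\lambda$ when $t_k$ is small.
\end{proof}

\end{document}
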